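\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\Mbar}{\overline M}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{Jacobians and pencils on complete families of nodal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the dimension of complete families of nodal curves. Over $\C$, we
show that a complete family of genus $g$ curves of compact type with smooth
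general member has at most $g-1$ moduli, as conjectured by Krichever. Thus a
compact subvariety of $A_g$ lying in the Torelli locus has dimension at most
$g-1$. In any characteristic, we show that a complete family of smooth curves
of gonality at most $k$ has at most $2k-4$ moduli, whatever the genus, and at
most $2k-2$ if irreducible nodal members are allowed. The second result
contains Diaz's bound $g-2$.
\end{abstract}

\maketitle
\tableofcontents

Let
\[ \pi:X\to B \]
be a family of stable curves of genus $g\geq2$ over an irreducible projective
base. Its \emph{number of moduli} is the dimension of the image of $B$ in
$\Mbar_g$. Intersection numbers on $X$ and on the relative Hilbert schemes
$X^{[k]}_B$, for which Ran \cite{Ra} developed a calculus, count the fibres
that have nodes or special linear series. We take up a question that comes
before any such count: how many moduli can the family have if fibres of a
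given kind are absent? When there are no singular fibres, the basic result is
Diaz's bound $g-2$. A node is either separating or not. Allowing only the
first kind gives the curves of \emph{compact type}, and allowing only the
second gives the \emph{irreducible} curves. We prove a bound for each class.

Our main result is the \emph{Compact Type Theorem} \ref{ct}. Over $\C$, if
all fibres are of compact type and the general one is smooth, then
\[ \text{number of moduli}\ \leq\ g-1. \]
This bound was conjectured by Krichever \cite{Kr}. It says that the closure
of the locus of Jacobians in $A_g$ contains no compact subvariety of dimension
$g$, although $A_g$ itself contains compact subvarieties of dimension about
$g^2/16$. The proof has two parts.
\begin{itemize}
\item The \emph{Period Theorem} \ref{period} bounds the moduli of a family of
curves on which a space of holomorphic $1$-forms has constant periods. It is
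local on the base.
\item Proposition \ref{large} concerns a complete family of abelian varieties,
generically simple, whose number of moduli is at least their dimension. It
shows that such a family has forms with constant periods along analytic
subvarieties of small codimension.
\end{itemize}
On a family of Jacobians, the first statement gains more dimensions than the
second loses.

Our second result is the \emph{Pencil Theorem} \ref{pencil}, which holds in
every characteristic. If all fibres are smooth and have gonality at most $k$,
then
\[ \text{number of moduli}\ \leq\ 2k-4, \]
independently of $g$. With irreducible nodal fibres the bound is $2k-2$. The
theorem actually bounds the dimension of the space of all pencils of degree
$k$ on the fibres, and for large $k$ this statement is Diaz's theorem. It
rests on the \emph{Vanishing Theorem} \ref{vanishing}, a relation of degree
$2k-2$ or $2k$ between two divisor classes attached to a family of
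$k$-sheeted covers of $\PP^1$.

The bound $g-2$ is due to Diaz \cite{Di1} in characteristic $0$ and to
Looijenga \cite{Lo} in general. The known complete subvarieties of $M_g$ have
dimension logarithmic in $g$; see \cite{Ch}. For compact type, Diaz \cite{Di2}
proved the bound $2g-3$, and Keel and Sadun \cite{KS} lowered it to $2g-4$
over $\C$ for $g\geq3$. Krichever \cite{Kr} states the bound
$\lfloor 3g/2\rfloor-2$ and gives families of reducible curves attaining it,
so our hypothesis on the general fibre is needed. So is characteristic $0$,
because the curves of $p$-rank zero form a complete family with $2g-3$ moduli
\cite{FG}. The closest earlier work is that of Grushevsky, Mondello, Salvati
Manni and Tsimerman \cite{GMST} on compact subvarieties of $A_g$. It gives
Theorem \ref{ct} for $g\leq15$ and for Hodge generic families. Their idea of
using the Ax--Schanuel theorem to produce a varying elliptic factor is the
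basis of \S\ref{elliptic}. Their examples show that for large $g$ no argument
about abelian varieties alone can suffice.

As for gonality, the Chow ring of the Hurwitz space of triple covers vanishes
above degree $2$ \cite{PV,CL}, which gives our bound for base-point-free
trigonal pencils. For $k=4,5$, Canning and Larson \cite{CL} showed that the
tautological ring is nonzero in degrees growing with $g$. So the Pencil Theorem
cannot be deduced from the vanishing of that whole ring, as Diaz's theorem is
in \cite{Lo}. Our Vanishing Theorem does use Looijenga's idea of stratifying
by the number of points in two fibres of a map to $\PP^1$.

We do not know whether $g-1$ is attained for $g\geq4$, and we do not improve
$g-2$ for curves of maximal gonality.

A preliminary \S0 contains a lemma on vector bundles and the published results
that we use. We prove the Period Theorem in \S1 and the Compact Type Theorem in
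\S2. The Vanishing and Pencil Theorems are proved in \S3, which can be read
independently of \S\S1--2.

\setcounter{section}{-1}
\section{Preliminaries}

\subsection{Conventions}
Varieties are irreducible and reduced. The ground field is $\C$, except in
\S3. Projective bundles parametrize quotients. A complete subvariety of
$\Mbar_g$ or $A_g$ has a finite cover that carries a family, and we pass to
such covers without comment.

\subsection{Sections and determinants}

\begin{lem}\label{bundle}
Let $C$ be a smooth non-hyperelliptic curve of genus $h\geq3$. Let $N\neq0$ be
a vector bundle on $C$ generated by a subspace $H\subset H^0(N)$. Assume that
$H^0(N^*)=0$ and that $K_C\otimes(\det N)^{-1}$ is effective. Then
\[ \dim H\leq h\qquad\text{or}\qquad 3(\dim H-\rk N)\leq 2h-2. \]
\end{lem}

\begin{proof}
We first filter $N$, by an argument of Paranjape and Ramanan \cite{PR}. Since
$N$ is not trivial, $\dim H>\rk N$. Choose a nonzero subbundle $N_1$ of least
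rank $r_1$ such that $H_1=H\cap H^0(N_1)$ has dimension $r_1+s_1$ with
$s_1\geq1$. By minimality, any $r_1$ linearly independent elements of $H_1$
generate a subsheaf of rank $r_1$. Hence the kernel of
$\bigwedge^{r_1}H_1\to H^0(\det N_1)$ contains no nonzero decomposable vector.
The decomposable vectors form a cone of dimension $r_1s_1+1$, so
$h^0(\det N_1)\geq r_1s_1+1$.

The bundle $N/N_1$ is generated by $H/H_1$ and its dual has no sections, so we
can repeat. We obtain line bundles $L_i$ and integers $r_i,s_i\geq1$ with
\[ \bigotimes L_i=\det N,\quad h^0(L_i)\geq r_is_i+1,\quad
\sum r_i=\rk N,\quad \sum(r_i+s_i)=\dim H. \]

Call a line bundle $L$ with $h^0(L)\geq2$ \emph{rational} if $|L|$ maps $C$
onto a rational curve. The map then has degree at least $3$, so
$\deg L\geq3(h^0(L)-1)$. If all the $L_i$ are rational, we get
$2h-2\geq3\sum s_i$, which is the second alternative.

Suppose next that $L$ is not rational and $h^0(L')\geq2$. By L\"uroth's
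theorem $L\otimes L'$ is not rational. We claim that
\begin{equation}\label{hopf}
h^0(L\otimes L')\geq h^0(L)+h^0(L').
\end{equation}
The argument is the usual one for the equality case of Clifford's theorem
\cite[Ch.~III]{ACGH}. Put $a=\dim|L|$ and $a'=\dim|L'|$. The addition map
$|L|\times|L'|\to|L\otimes L'|$ is finite. If \eqref{hopf} fails, it is
surjective, and $|L\otimes L'|$ maps $C$ onto a nondegenerate curve
$\Gamma\subset\PP^{a+a'}$. A general hyperplane section of $\Gamma$ then comes
from a divisor $E+E'$ with $E\in|L|$, $E'\in|L'|$. Its points coming from $E$
lie on all the hyperplanes of $E+|L'|$, hence in a $\PP^{a-1}$. By the general
position theorem there are at most $a$ of them. Likewise at most $a'$ come from
$E'$. So $\deg\Gamma\leq a+a'$ and $\Gamma$ is rational, a contradiction.

If some $L_i$ is not rational, start with it and apply \eqref{hopf} repeatedly:
\[ h\geq h^0(\det N)\geq\sum(r_is_i+1)\geq\sum(r_i+s_i)=\dim H. \qedhere \]
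\end{proof}

\subsection{Variations of weight one}\label{vhs}
Let $A\to B$ be a polarized abelian scheme over a smooth projective variety,
and $\VV$ the variation of Hodge structure on the groups $H^1(A_b,\Q)$. On the
universal cover $\tilde B$ we identify these groups with one space $V$, and
write $F_b\subset V_\C$ for the part of type $(1,0)$. The number of moduli of
$A/B$ is the generic rank of the period map $\phi:b\mapsto F_b$.

After a finite \'etale cover, the Zariski closure $G$ of the monodromy group is
connected; we always assume this. Further generically finite base changes do
not alter $G$, nor therefore the subvariations of $\VV$. We use the following
facts.

\begin{itemize}
\item[(H1)] \cite{An,De1} The $\Q$-group $G$ is semisimple, and is normal in
the generic Mumford--Tate group. This holds over any smooth base variety. The
map $\phi$ takes values in one $G(\R)^+$-orbit $\DD$, the Hermitian symmetric
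domain of $G$. The simple factors of $G_\R$ are absolutely simple, and the
Hodge cocharacter is trivial exactly on the compact ones. Each Galois orbit of
simple factors contains a noncompact one.

\item[(H2)] \cite[1.13]{De2} As a complex variation,
$V_\C=\bigoplus L_i\otimes H_i$, where the $H_i$ are constant complex Hodge
structures and the $L_i$ are variations that are irreducible and pairwise
non-isomorphic as $G$-modules. We call the $L_i$ the \emph{constituents}. Each
is a tensor product of irreducible representations of distinct simple factors.
At most one of these factors is noncompact, since $V$ has only two Hodge types.

\item[(H3)] \cite{Sa}, \cite[\S1.3]{De1} Let $W$ be the representation of a
noncompact factor that occurs in a constituent. Either the image of the factor
is all of $SL(W)$, $Sp(W)$ or $SO(W)$, and we call $W$ \emph{standard}; or the
domain of the factor has dimension $r$ and $W$ is one of the following:
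\begin{itemize}
\item[--] $\bigwedge^j\C^{r+1}$ for $SU(r,1)$, with $r\geq4$ and
$2\leq j\leq r-1$;
\item[--] a spin or half-spin representation of $Spin(2,r)$, of dimension
$2^{\lfloor(r+1)/2\rfloor}$, with $r=5$ or $r\geq7$.
\end{itemize}

\item[(H4)] (Ax--Schanuel, \cite[Thm.~1.1]{BT}) Let $\Sigma$ be an algebraic
subvariety of codimension $c$ in the compact dual of $\DD$. Let $E$ be an
irreducible component of $\phi^{-1}(\Sigma)$ of codimension less than $c$ in
$\tilde B$. Then the connected monodromy group of the Zariski closure of the
image of $E$ in $B$ is a proper subgroup of $G$.
\end{itemize}

\subsection{Endomorphisms}\label{albert}
Let $V$ be a polarized rational Hodge structure of weight one and dimension
$2g$. Let $D$ be a division algebra of Hodge endomorphisms, stable under the
Rosati involution $*$. Write $m=\dim_DV$, let $d^2$ be the dimension of $D$
over its centre, and let $e$ be the degree of the maximal totally real subfield
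of the centre. The polarization is the trace of a skew-Hermitian form on the
$D$-module $V$. For any nondegenerate skew-Hermitian $D$-module, the $D$-linear
Hodge structures polarized by the trace form make up a nonempty connected
Hermitian domain $\DD(V)$ \cite[\S4]{Ko}. There are four types
\cite[Ch.~5, 9]{BL}:
\[
\begin{array}{c|c|c|c|c}
\text{type}&D&g&\dim\DD(V)&c\\ \hline
\mathrm{I}&\text{totally real field}&em/2&em(m+2)/8&em/2\\
\mathrm{II}&\text{indefinite quaternion}&2em&em(m+1)/2&e(2m-1)\\
\mathrm{III}&\text{definite quaternion}&2em&em(m-1)/2&e(2m-3)\\
\mathrm{IV}&\text{centre a CM field}&emd^2&\sum_{j=1}^e p_jq_j&e(m-1)d^2
\end{array}
\]
In type IV the $(p_j,q_j)$ are the signatures of the form, with $p_j\geq q_j$
and $p_j+q_j=md$. The last column is the number
$c=\dim\DD(V)-\dim\DD(P^\perp)$, when $V$ contains a hyperbolic plane $P$ over
$D$. It is obtained by replacing $m$ by $m-2$ and $(p_j,q_j)$ by
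$(p_j-d,q_j-d)$. In all cases $c\leq g$.

The Hasse principle for Hermitian forms gives the following.
\begin{itemize}
\item[(H5)] \cite[Ch.~10]{Sch} The module $V$ contains a hyperbolic plane in
type I; in type II if $m\geq2$; in type III if $m\geq5$; and in type IV if
$m\geq3$ and all $q_j\geq d$.
\end{itemize}

\section{Curves with constant periods}

\subsection{Set-up}
Let $Y\to S$ be a holomorphic family of smooth projective curves of genus
$h\geq2$ over a polydisc, with injective Kodaira--Spencer map at every point.
Identify the groups $H^1(Y_s,\C)$ with one another. Let $U$ be a fixed subspace
of dimension $u\geq2$ that is of type $(1,0)$ on every fibre. We call $U$
\emph{primitive} if there is no fibre on which it is pulled back from another
smooth curve by a map of degree greater than $1$.

\begin{thm}[Period Theorem]\label{period}
If $U$ is primitive, then
\[ \dim S\leq\max\Bigl\{h-u,\ \frac{2h-5}{3}\Bigr\}. \]
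\end{thm}

For $u=2$ the bound $h-2$ is attained by curves on a fixed abelian surface.
Our space $U$ need not be defined over $\Q$, so there is in general no abelian
variety to map to. But the normal bundle of such a map still makes sense.

\subsection{The normal bundle}
After shrinking $S$, choose a section of $Y\to S$. Integrating the forms of $U$
from this section gives a multivalued holomorphic map $a:Y\to U^*$. Its periods
are constant, so its differential
\[ da:T_Y\to U^*\otimes\OO_Y \]
is single-valued. On a fibre $C=Y_s$, let $N$ be the quotient of
$U^*\otimes\OO_C$ by the saturation of $da(T_C)$. Then $N^*$ is the kernel of
the evaluation map $U\otimes\OO_C\to K_C$. Consequently
\begin{equation}\label{normal}
\rk N=u-1,\qquad H^0(N^*)=0,\qquad \det N=K_C(-\text{base divisor of }U).
\end{equation}
For $\xi\in T_sS$ and $v\in U^*$, choose local lifts $\tilde\xi$ of $\xi$ along
$C$. The classes of $da(\tilde\xi)+v$ in $N$ do not depend on the lifts. This
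defines a linear map
\[ \nu_s:T_sS\oplus U^*\to H^0(N), \]
whose image generates $N$.

The next statement is an analogue of a lemma of Arbarello and Cornalba
\cite{AC}. Its proof is the Castelnuovo--de Franchis argument over a disc, as
used in \cite{GST}.

\begin{lem}\label{injective}
If $U$ is primitive, then $\nu_s$ is injective for general $s$.
\end{lem}

\begin{proof}
The kernel of $\nu_s$ is that of the map
\[ T_sS\oplus U^*\to{\textstyle\bigwedge^2}U^*\otimes H^0(K_{Y_s}),\qquad
(\xi,v)\mapsto(da(\tilde\xi)+v)\wedge da|_{Y_s}, \]
which depends holomorphically on $s$. The kernel meets $U^*$ trivially, because
$U$ defines a nonconstant map from $Y_s$ to projective space.

Suppose that it is nonzero for all $s$. On an open subset of $S$ it then has a
holomorphic section $(\xi,v)$ with $\xi$ nowhere zero. Restrict the family to an
integral curve of $\xi$, with parameter $z$, and replace $a$ by
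$a+\int v\,dz$. On the resulting surface, $da$ has rank at most $1$. Its
components $\theta_1,\dots,\theta_u$ are therefore closed holomorphic $1$-forms
with $\theta_i\wedge\theta_j=0$, and they restrict to a basis of $U$ on each
fibre.

The meromorphic function $f=\theta_2/\theta_1$ is nonconstant on the fibres,
and $df\wedge\theta_1=d\theta_2=0$. Hence $\theta_i=f_i\,df$ with $f_i$
meromorphic and $df_i\wedge df=0$. Put $\Psi=(f,f_1,\dots,f_u)$. Near a general
point, $(f,z)$ are coordinates on the surface and $\Psi$ depends on $f$ alone.
So for $z$ in a small disc, the irreducible algebraic curves
$\overline{\Psi(Y_z)}$ share an open piece, and therefore coincide. Let $C'$ be
the smooth projective model of this curve. The forms $f_i\,df$ are pulled back
by the maps $Y_z\to C'$. Since $U$ is primitive, these maps are isomorphisms.
This contradicts the injectivity of the Kodaira--Spencer map.
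\end{proof}

\subsection{Conclusion of proof}
Put $t=\dim S$ and let $C=Y_s$ be a general fibre. If $C$ is not hyperelliptic,
apply Lemma \ref{bundle} to $N$ and to the image $H$ of $\nu_s$. The hypotheses
hold by \eqref{normal}, and $\dim H=t+u$ by Lemma \ref{injective}. We get
$t+u\leq h$ or $3(t+1)\leq2h-2$, as required.

Otherwise all fibres are hyperelliptic. Let $\iota$ be the involution of $Y$,
and choose the section to consist of Weierstrass points, so that
$\iota^*da=-da$. The map given by $U$ factors through the double cover
$\rho:C\to\PP^1$. Hence $N=\rho^*N_0$, where $N_0$ is a quotient of
$U^*\otimes\OO_{\PP^1}$ of degree at most $h-1$. For the natural action of
$\iota$ on $\rho^*N_0$, the sections $\nu_s(\xi,0)$ are anti-invariant. The space
of anti-invariant sections is $H^0(N_0(-h-1))$. It vanishes, because $N_0$ is a
sum of line bundles of degrees between $0$ and $h-1$. So Lemma \ref{injective}
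gives $t=0\leq h-u$. \qed

\section{Families of compact type}

\subsection{Set-up}
The \emph{Torelli locus} is the closure in $A_g$ of the locus of Jacobians of
smooth curves.

\begin{thm}[Compact Type Theorem]\label{ct}
Let $Z\subset\Mbar_g$ be a complete subvariety that meets $M_g$ and consists of
curves of compact type. Then $\dim Z\leq g-1$. More generally, every complete
subvariety of $A_g$ contained in the Torelli locus has dimension at most $g-1$.
\end{thm}

We shall split the Jacobian into simple factors. Those with fewer moduli than
their dimension cause no trouble. The others are described by the following
result, in which no curves appear. Notation is as in \S\ref{vhs}.

\begin{prop}\label{large}
Let $A\to B$ be a polarized abelian scheme of relative dimension $g\geq1$ over a
smooth projective variety. Assume that the variation $\VV$ is irreducible and
that the number of moduli $n$ is at least $g$. Then $V_\C$ has a $G$-stable
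subspace of the form $W\otimes M$ such that, for all $b\in\tilde B$,
\[ F_b\cap(W\otimes M)=F_bW\otimes M. \]
Here $F_bW\subset W$ is a nonzero subspace varying holomorphically with $b$. Its
codimension $q$ and the number $u=\dim M$ satisfy
\begin{equation}\label{uq}
u\geq2,\qquad q<u,\qquad 3q\leq g.
\end{equation}
\end{prop}

The proof occupies the next three subsections. Note that $\VV$ is irreducible
and nonconstant, so no constituent is trivial.

\subsection{Compact factors}
Suppose that $G_\R$ has a compact simple factor. As $G$ acts faithfully, some
constituent $L$ involves this factor. Write $L=L'_1\otimes\dots\otimes L'_l$ as a
product of nontrivial representations of distinct simple factors, with $L'_1$ of
the largest dimension.

We may assume that $L'_1$ belongs to a compact factor. If $l=1$ this is already
so. If $l>1$, use (H1) to find a Galois conjugate of $L$ in which $L'_2$ belongs
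to a noncompact factor. This conjugate is again a constituent, so by (H2) all its
other factors are compact.

Realize $L$ as a subvariation of $V_\C$. Write $L=W\otimes M$, where $M$ is the
product of the $L'_i$ belonging to compact factors, and $W$ is the remaining one,
or $\C$ if there is none. Then $u\geq\max\{2,\dim W\}$. The Hodge cocharacter is
trivial on the compact factors, so the Hodge filtration of $L$ has the stated
form. Replacing $L$ by its complex conjugate if necessary, we may assume
$\dim F_bW\geq q$. Then $F_bW\neq0$, $q\leq u/2$ and $g\geq qu$.

This gives \eqref{uq} unless $u=2$, $q=1$ and $\dim W=2$. In that case the
invariant bilinear form on $L$ is symmetric. Hence $L\neq V_\C$ and $g\geq3$.

\subsection{No compact factors}
From now on suppose that $G_\R$ has no compact factor. By (H1) and (H2), each
constituent is a representation of a single simple factor and has both Hodge
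types. So each $H_i$ in (H2) has only one Hodge type, and $D=\End_G(V)$ consists
of Hodge endomorphisms. As $\VV$ is irreducible, $D$ is a division algebra and
$V$ is an irreducible $G$-module. The constituents are therefore Galois
conjugate, and $G$ is almost simple over $\Q$.

In the notation of \S\ref{albert}, each constituent has dimension $md$ and
multiplicity $d$. In type IV their Hodge numbers are the $(p_j,q_j)$ and
$(q_j,p_j)$. We have $\DD\subset\DD(V)$, so
\[ g\leq n\leq\dim\DD\leq\dim\DD(V). \]
By the table, this forces
\begin{equation}\label{rank}
m\geq3\ \text{ in type II},\qquad m\geq5\ \text{ in type III},\qquad
m\geq4\ \text{ in type IV}.
\end{equation}

\begin{lem}\label{full}
$\DD=\DD(V)$.
\end{lem}

\begin{proof}
Suppose that the constituents $W$ are not standard. Each simple factor
contributes $r$ to $\dim\DD$, with $r$ as in (H3). It contributes at least
$\dim W$ to $2g$, and at least $2\dim W$ if $W$ is not symplectic. In the list of
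(H3) we have $\dim W>2r$, except for the spin cases $r=5,8$. In those two cases
$W$ is not symplectic and $\dim W>r$. Hence $\dim\DD<g$, a contradiction.

So the constituents are standard. Let $G'\supset G$ be the derived group of the
identity component of the centralizer of $D$ in $Sp(V)$. Over $\C$ it is a
product of groups $SL(W)$, $Sp(W)$ or $SO(W)$, one for each pair $\{W,W^*\}$ of
constituents, and $G$ maps onto each of them. The group $SO_8$ is excluded by
\eqref{rank}. Every other simple classical group has, up to duality, only one
standard representation of a given dimension. Hence distinct pairs belong to
distinct simple factors of $G$, and $G=G'$. The domain of $G'$ is $\DD(V)$.
\end{proof}

Suppose that we are in type IV and that some $q_j<d$. Take for $W$ the
constituent with Hodge numbers $(p_j,q_j)$, and for $M=\C^d$ its multiplicity
space. Then $1\leq q<u=d$ and $g\geq md^2\geq3q$, so Proposition \ref{large}
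holds.

In every other case, (H5) and \eqref{rank} show that $V$ contains a hyperbolic
plane $P$ over $D$. We show that this is impossible.

\subsection{A varying elliptic factor}\label{elliptic}
We follow the method of \cite{GMST}. Write $P=D\otimes_\Q\Q^2$, so that the
polarization is the product of the positive form $\operatorname{tr}(xy^*)$ on $D$
and the standard alternating form on $\Q^2$. A point $\zeta$ of the upper half
plane gives a Hodge structure on $\Q^2$, that of an elliptic curve $E_\zeta$. It
thus gives a $D$-linear polarized Hodge structure $F_\zeta P\subset P_\C$. Put
\[ \Sigma_\zeta=\{F\in\DD: F\supset F_\zeta P\}. \]
At a point of $\Sigma_\zeta$, both $P$ and $P^\perp$ are sub-Hodge structures. By
Lemma \ref{full}, $\Sigma_\zeta\simeq\DD(P^\perp)$. It is a submanifold of $\DD$
defined by algebraic equations, of codimension $c\leq g\leq n$.

Choose a Hodge generic point $b\in\tilde B$ at which $d\phi$ has rank $n$. Fix
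$\zeta_0$, and choose $\gamma_0\in G(\R)^+$ with
$\phi(b)\in\gamma_0\Sigma_{\zeta_0}$. We claim that
$\phi^{-1}(\gamma_0\Sigma_{\zeta_0})$ has codimension $c$ at $b$.

If not, let $E$ be a component through $b$ of smaller codimension, and $B'$ the
Zariski closure of its image in $B$. By (H4), the connected monodromy group of
$B'$ is a proper subgroup of $G$. As $B'$ contains a Hodge generic point, it has
the same generic Mumford--Tate group as $B$. By (H1), applied to a resolution of
$B'$, the subgroup is normal, hence trivial. So $\phi$ is constant on $E$. But the
fibre of $\phi$ through $b$ has codimension $n\geq c$ there. This proves the
claim.

Thus the $c$ local equations of $\gamma_0\Sigma_{\zeta_0}$ have an isolated zero
at $b$ on a suitable $c$-dimensional slice of $\tilde B$. An isolated zero of a
holomorphic map between manifolds of the same dimension persists under small
perturbations. Hence $\phi(\tilde B)$ meets $\gamma\Sigma_\zeta$ for all
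$(\gamma,\zeta)$ close to $(\gamma_0,\zeta_0)$. Since $G(\Q)$ is dense in $G(\R)$,
we may take $\gamma$ rational. At a point of $\gamma\Sigma_\zeta$, the rational
subspace $\gamma P$ is then a sum of copies of $H^1(E_\zeta,\Q)$. So for every
$\zeta$ near $\zeta_0$, some fibre of $A$ contains an elliptic curve isogenous to
$E_\zeta$.

On the other hand, only countably many isomorphism classes of elliptic curves
occur in the fibres of $A$. Indeed, each such curve is the image of an
endomorphism. The scheme of endomorphisms of $A/B$ has countably many connected
components, each finite over $B$ and hence complete. On a component where the
image is an elliptic curve, its $j$-invariant is constant. This contradiction
proves Proposition \ref{large}. \qed

\subsection{Proof of the Compact Type Theorem}
The first statement follows from the second by Torelli's theorem, since a curve
of compact type has a compact Jacobian. Every point of the Torelli locus is a
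product of Jacobians, and after a generically finite base change the
decomposition of the general member extends to the whole family. So it suffices
to prove the following. Let $A\to B$ be an abelian scheme of relative dimension
$g\geq1$ over a smooth projective variety. Suppose that over a dense open set
$B^\circ$ it is the Jacobian of a smooth family $X\to B^\circ$. Then its number
of moduli $n$ is at most $g-1$.

Write $\VV=\bigoplus\VV_\alpha$ as a sum of irreducible variations, of rank
$2g_\alpha$ and with $n_\alpha$ moduli. Call $\alpha$ \emph{large} if
$n_\alpha\geq g_\alpha$. If no index is large, then
$n\leq\sum(g_\alpha-1)\leq g-1$. Otherwise choose, for each large $\alpha$, a
subspace $W_\alpha\otimes M_\alpha$ as in Proposition \ref{large}, with invariants
$u_\alpha,q_\alpha$. Put $u=\sum u_\alpha$ and $q=\sum q_\alpha$.

\smallskip
\emph{Step 1: a minimal quotient curve.}
Let $R\subset V$ be the smallest rational subspace whose complexification contains
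$F_bW_\alpha\otimes M_\alpha$ for all large $\alpha$ and all $b\in\tilde B$. It is
invariant under monodromy, and meets $V_\alpha$ nontrivially for each large
$\alpha$.

Consider the smooth families of curves $Y\to B^\circ$ receiving a finite map from
$X$ and such that $R$ is pulled back from $H^1(Y_b,\Q)$. Here we allow $B$ to be
replaced by a generically finite cover, and $B^\circ$ to shrink. One such family
is $X$ itself. Choose $Y$ of least genus $h$; we have $h\geq u\geq2$. After
shrinking $B^\circ$, we may assume:
\begin{itemize}
\item[$(*)$] on no fibre $Y_b$ is $R$ pulled back by a map of degree greater
than $1$.
\end{itemize}
Indeed, the target of such a map has genus between $2$ and $h-1$, and its degree
is bounded. Maps of this genus and degree are parametrized by a scheme of finite
type over $B^\circ$, on which the condition on $R$ is open and closed. By
minimality of $h$, no component satisfying the condition dominates $B^\circ$.

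The subvariation $\VV_Y\subset\VV$ defined by $Y$ contains $R$, hence contains
every large $\VV_\alpha$. Therefore $\VV/\VV_Y$ is isomorphic to a sum of summands
that are not large, and has at most $g-h$ moduli. If $n_Y$ is the number of moduli
of $Y$, it follows that
\begin{equation}\label{split}
n\leq n_Y+g-h.
\end{equation}
Also, by \eqref{uq},
\begin{equation}\label{total}
q\leq u-1,\qquad 3q\leq h.
\end{equation}

\smallskip
\emph{Step 2: fixing periods.}
The pairs consisting of a point $b\in\tilde B$ and vectors
$w_\alpha\in F_bW_\alpha$ form a connected complex manifold. Choose a very general
such pair, and put
\[ U=\bigoplus_{\alpha\text{ large}}w_\alpha\otimes M_\alpha,\qquad \dim U=u. \]
For a rational subspace $R'\not\supset R$, the condition $U\subset R'_\C$ defines a
proper analytic subset of this manifold. There are only countably many $R'$. Hence
every rational subspace whose complexification contains $U$ contains $R$.

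Choose a polydisc $S_0$ of dimension $n_Y$ through $b$, lying over $B^\circ$, on
which the Kodaira--Spencer map of $Y$ is injective. The locus
\[ \{s\in S_0:\ w_\alpha\in F_sW_\alpha\ \text{ for all large }\alpha\} \]
contains $b$ and is defined by $q$ equations. So it contains a polydisc $S$ of
dimension at least $n_Y-q$. Over $S$, the fixed subspace $U$ of $H^1(Y_s,\C)$ is
of type $(1,0)$. If $U$ is pulled back by a map $Y_s\to C'$, then so is $R$,
because the image of $H^1(C',\Q)$ is a rational subspace. So $U$ is primitive by
$(*)$.

The Period Theorem \ref{period} and \eqref{total} now give
\[ n_Y\leq q+\max\Bigl\{h-u,\ \frac{2h-5}{3}\Bigr\}\leq h-1. \]
With \eqref{split}, this yields $n\leq g-1$. \qed

\subsection{Example: low genus and cyclic covers}
The boundary of the Satake compactification of $A_g$ has codimension $g$, so
general complete intersections give compact subvarieties of dimension $g-1$. For
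$g=2,3$ the Torelli locus is all of $A_g$, and Theorem \ref{ct} is sharp.

Compact factors do occur for complete families of Jacobians. For a prime
$p\geq5$, the curves $y^p=\prod_{i=1}^p(x-x_i)$ have genus $\binom{p-1}2$ and $p-3$
moduli. Their admissible degenerations are totally ramified over every node, so all
stable limits are of compact type. The forms $x^j\,dx/y^{p-1}$, $0\leq j\leq p-3$,
span an entire eigenspace of $H^1$, which is therefore a space $U$ as in \S1.

\section{Pencils}
In this chapter the ground field is algebraically closed, of any characteristic.
Chow groups have rational coefficients, and line bundles are written additively.

\subsection{The vanishing theorem}
Let $X/B$ be a family of connected nodal curves of arithmetic genus $g\geq2$ over
a variety. Let $P\to B$ be a $\PP^1$-bundle and
\[ f:X\to P \]
a finite $B$-morphism of degree $k$; it is automatically flat. Put
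\[ \omega=\omega_{X/B},\qquad \tau=\omega_{P/B},\qquad \eta=\Nm_f(\omega). \]
The fibres of $f$ define a map $P\to X^{[k]}_B$, and $\eta$ is the pullback of the
class written $[k]_*\omega$ in \cite{Ra}. It has degree $2g-2$ on the fibres of
$P/B$. Hence there is a line bundle $\ell$ on $B$ with
\[ \eta=\ell-(g-1)\tau. \]
Set $\epsilon=1$ if all fibres of $X/B$ are smooth, and $\epsilon=0$ otherwise.

\begin{thm}[Vanishing Theorem]\label{vanishing}
Every monomial of degree $2k-2\epsilon$ in $\tau$ and $\ell$ annihilates $A_*(P)$.
\end{thm}

For $y\in P$, let $s(y)$ be the number of distinct points of $f^{-1}(y)$ that are
not nodes. Thus $\epsilon\leq s(y)\leq k$.

\begin{lem}\label{fibre}
The sets $\{s\leq j\}$ are closed in $P$. If $y:T\to P$ is a morphism from a
variety along which $s$ is constant, then
\[ \ell=(g-1+s)\,y^*\tau \]
in $\Pic(T')\otimes\Q$ for some finite surjective $T'\to T$.
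\end{lem}

\begin{proof}
Let $y:T\to P$ be any morphism from a variety. Normalize $T$ in a finite extension
of its function field over which the points of the generic fibre $f^{-1}(y)$ are
rational, and call the result $T'$. These points extend to sections $x_i$ of the
finite flat $T'$-scheme $f^{-1}(y)$, and the sections cover it. Let $e_i$ be their
generic multiplicities. The norm of a function $\varphi$ on $f^{-1}(y)$ is
$\prod(x_i^*\varphi)^{e_i}$, as one checks at the generic point. Hence
\[ y^*\eta=\sum e_i\,x_i^*\omega. \]
Let $x_1,\dots,x_{s_0}$ be the sections that are generically not nodes. The others
are nodes everywhere. So $s\leq s_0$ along $T'$, with equality exactly on the open
set where $x_1,\dots,x_{s_0}$ are distinct smooth points. The first assertion
follows by noetherian induction.

Suppose that $s$ is constant. For $i\leq s$, the divisor $f^{-1}(y)$ then equals
$e_ix_i$ near the section $x_i$. Restricting its ideal to $x_i$ gives
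$y^*\tau=e_i\,x_i^*\omega$. For $i>s$, the square of the residue trivializes
$x_i^*\omega^{\otimes2}$. Therefore $y^*\eta=s\,y^*\tau$ up to torsion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Let $Q=P\times_BP$, with projections $y,z$ and diagonal $\Delta$. Write
$\tau_y,\tau_z$ for the pullbacks of $\tau$, so that $\tau_y+\tau_z=-2\Delta$.
Define closed subsets
\[ Q_j=\Delta\cup\{s(y)+s(z)\leq j\},\qquad Q_{2k}=Q. \]

We claim that $\tau_y$ and $\ell$ send a cycle on $Q_j$ to a class represented by a
cycle on $Q_{j-1}$. It suffices to treat a subvariety $W\subset Q_j$ not contained
in $Q_{j-1}$. On $T=W\setminus Q_{j-1}$ the sum $s(y)+s(z)$ is constant, so by
semicontinuity both terms are constant. By Lemma \ref{fibre}, on a finite cover of
$T$ we have
\[ \ell=(g-1+s(y))\,\tau_y=(g-1+s(z))\,\tau_z,\qquad \tau_z=-\tau_y. \]
Both coefficients are positive, so $\tau_y$ and $\ell$ are torsion there. Hence they
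annihilate $[T]$, and the claim follows from the localization sequence.

Let $\mu$ be a monomial of degree $2k-2\epsilon$ and let $\beta\in A_*(P)$. By the
claim, $y^*(\mu\cap\beta)$ is represented by a cycle on $Q_{2\epsilon}$. A subvariety
of $Q_{2\epsilon}$ either lies in $\Delta$ or satisfies $s(y)=s(z)=\epsilon$
everywhere. In both cases $\tau_y-\tau_z$ annihilates its class, in the second by
Lemma \ref{fibre}. Since $\tau_z$ has degree $-2$ on the fibres of $y$, we obtain
\[ 0=y_*\bigl((\tau_y-\tau_z)\cap y^*(\mu\cap\beta)\bigr)=2\,\mu\cap\beta. \qedhere \]
\end{proof}

\subsection{The space of pencils}
Now let $X/B$ be a family of irreducible nodal curves of genus $g\geq2$. Assume
that $B$ is a projective variety and that $B\to\Mbar_g$ is finite. Then $\omega$ is
nef on $X$ \cite[Thm.~0.4]{Ke}, and $\kappa=\pi_*(\omega^2)=12\lambda-\delta$ is
ample on $B$ \cite[\S5]{Mu}.

A \emph{pencil of degree $k$} on a fibre is a pair $(F,V)$, where $F$ is a
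torsion-free sheaf of rank $1$ and degree $k$, and $V\subset H^0(F)$ has dimension
$2$. Equivalently, it is a line in a fibre of the Abel map from $X^{[k]}_B$ to the
compactified Jacobian $\bar J^k$ \cite{AK}. The pencils form a projective scheme
$G^1_k(X/B)$.

\begin{thm}[Pencil Theorem]\label{pencil}
If $G^1_k(X/B)$ is not empty, its dimension is at most $2k-2$, and at most $2k-4$
if all fibres of $X/B$ are smooth.
\end{thm}

\begin{cor}\label{gonality}
Let $Z\subset\Mbar_g$ be a complete subvariety contained in the closure of the locus
of smooth curves of gonality at most $k$. If $Z\subset M_g$, then $\dim Z\leq2k-4$.
If $Z$ consists of irreducible curves, then $\dim Z\leq2k-2$.
\end{cor}

\begin{proof}
Pencils specialize to pencils, so $G^1_k(X/B)\to B$ is surjective for a family over
a finite cover $B$ of $Z$.
\end{proof}

We prove the theorem by induction on $k$; there are no pencils for $k\leq0$. Fix an
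irreducible component of $G^1_k(X/B)$, of dimension $n$. A general hypersurface of
high degree in the tautological family of lines over it contains no fibre. So the
component has a finite cover $T$ over which we can choose a member of each pencil.
Dualizing the universal ideal then gives a $T$-flat sheaf $\FF$ on $X_T$, with a
rank $2$ bundle $V\to\pi_*\FF$ inducing the given pencils.

Put $X'=\PP(\FF)$. By \cite[\S5]{EP}, $X'/T$ is a family of nodal curves. It is
obtained from $X_T$ by inserting a line at each node where the sheaf is not locally
free. The bundle $\OO(1)$ has degree $k$ on the fibres and degree $1$ on each inserted
line, and $\omega_{X'/T}$ is the pullback of $\omega$. Let $W\subset X'$ be the zero
locus of the evaluation map $V\to\OO(1)$.

\subsection{Base points}
Suppose that $W\neq\emptyset$. It is the zero locus of a section of a rank $2$ bundle
on $X'$, which has pure dimension $n+1$. So $\dim W\geq n-1$.

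A point of $W$ is a point of $T$, giving a pencil $(F,V)$, together with a subsheaf
$F'\subset F$ of colength $1$ such that $V\subset H^0(F')$. Sending it to $(F',V)$
defines a map
\[ W\to G^1_{k-1}(X/B). \]
For fixed $F'$, the sheaves $F\supset F'$ correspond by duality to points of the curve
$\PP(F'^\vee)$. As $T$ is finite over $G^1_k(X/B)$, the fibres of our map have
dimension at most $1$. Hence $n\leq\dim G^1_{k-1}(X/B)+2$, and the inductive hypothesis
gives the result.

\subsection{Positivity and conclusion of proof}
Suppose that $W=\emptyset$. Then we have a finite map $f:X'\to P=\PP(V)$ of degree $k$,
and the associated classes $\tau,\eta,\ell$. We shall show that $\eta+\ell$ is nef and
big on $P$. Then $(\eta+\ell)^{n+1}>0$, so the Vanishing Theorem gives
$n+1<2k-2\epsilon$, which is the required bound.

Pushing the fibres of $f$ forward to $X$ gives a map to the relative symmetric product,
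\[ \sigma:P\to X^{(k)}_B. \]
We have $\eta=\sigma^*\omega^{(k)}$, where $\omega^{(k)}$ is the class that pulls back to
$\sum p_i^*\omega$ on $X^k_B$. It is nef, and ample over $B$. Hence
$\omega^{(k)}+\kappa/(4g-4)$ is ample, and it suffices to prove the next two lemmas.

\begin{lem}
The class $\ell-\kappa/(4g-4)$ is nef on $T$.
\end{lem}

\begin{proof}
Pull everything back to a smooth projective curve. The class $\xi=-\tau/2$ has square
$0$, and has degree $1$ on the fibres of the ruled surface $P$. Thus
\[ \deg\ell=\xi\cdot\eta=f^*\xi\cdot\omega. \]
On the components of $X'$ swept out by inserted lines, $\omega$ is numerically trivial.
So both $f^*\xi\cdot\omega$ and $\deg\kappa=\omega^2$ may be computed on a resolution of
the one remaining component. On its fibres, $\omega$ has degree $2g-2$ and $f^*\xi$ has
some degree $k'\geq1$. By the Hodge index theorem,
\[ 0\geq\bigl((2g-2)f^*\xi-k'\omega\bigr)^2=k'^2\deg\kappa-(4g-4)k'\deg\ell. \]
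As $\deg\kappa\geq0$, we get $(4g-4)\deg\ell\geq\deg\kappa$.
\end{proof}

\begin{lem}
The map $\sigma$ is generically finite onto its image.
\end{lem}

\begin{proof}
First, $T\to\bar J^k$ is finite. Otherwise, for some sheaf $F$ on a fibre $C$, the
Grassmannian of $2$-planes in $H^0(F)$ would contain a complete curve of pencils
generating $F$. But $H^0(F)$ maps $\PP(F)$ onto a curve in projective space, and a pencil
fails to generate $F$ when its centre meets that curve. These pencils form a hypersurface
in the Grassmannian, which meets every complete curve.

Now let $y\in P$ lie in the dense open set where $f^{-1}(y)$ contains no node of $X'/T$,
and let $F$ be the corresponding sheaf on $C$. The cycle $\sigma(y)$ is the sum of a
divisor $E$ on the smooth locus of $C$ and of the nodes where $F$ is not locally free. The
sheaf $F$ is the direct image of $\OO(E)$ from the normalization of $C$ at those nodes. So
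$\sigma(y)$ determines $F$, and a section of $F$ up to scalar. Hence $\sigma$ has finite
fibres on this open set.
\end{proof}

This completes the proof of the Pencil Theorem. \qed

\subsection{Example: Diaz's bound}
For $k\geq2g$, the pencils of degree $k$ on a smooth curve of genus $g$ form a Grassmann
bundle over $\Pic^k$, of dimension $g+2(k-g-1)=2k-2-g$. For a smooth family the Pencil
Theorem therefore reads
\[ \dim B+2k-2-g\leq2k-4, \]
that is, $\dim B\leq g-2$. This is the theorem of Diaz and Looijenga. A single curve of
genus $2$, or a complete curve in $M_3$, shows that the bound $2k-4$ of Theorem
\ref{pencil} is attained.

\subsection{Example: extremal families}
Work over $\C$, and suppose that $Z\subset M_g$ is complete of dimension $g-2$. The class
$\kappa^{g-2}$ is positive on $Z$, and by \cite{Lo} it is a multiple of the class of the
hyperelliptic locus. So $Z$ meets that locus. For $2\leq k\leq g/2+1$, the curves of
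gonality at most $k$ form an irreducible subvariety of codimension $g+2-2k$ containing the
hyperelliptic locus. Its intersection with $Z$ has dimension at least $2k-4$, and by
Corollary \ref{gonality} exactly $2k-4$.

Thus an extremal family meets each of these gonality loci properly. Conversely, any
improvement of the bound $2k-4$ of Corollary \ref{gonality} for a single $k\geq3$ would
improve Diaz's bound in every genus $g\geq2k-2$.

\end{document}
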